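\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\mob}{{\mathsf m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\git}{/\!/}
\newcommand{\st}{{\rm st}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Intersection Betti numbers of linear symplectic reductions via Gauss sums}
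\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The intersection Betti numbers of the Hamiltonian reduction $\mu^{-1}(0)\git G$ are determined for every complex reductive group and every symplectic representation. The representation need not be of cotangent type, the moment map need not be flat, and no symplectic resolution is required. The answer is a recursion of Kazhdan--Lusztig type, whose input is a sum of Gauss sums over nilpotent orbits. It is solved in closed form for all representations of $\SL_2$, for tori (recovering a result of Proudfoot--Webster), and for the local models of $G$-character varieties of surfaces of genus at least two.
\end{abstract}

By a {\em pair} $(G,M)$ we mean a connected reductive group $G$, with Lie algebra $\g$, and a representation $M$ with an invariant symplectic form $\omega$. We put $\dim M=2m$ and $d=m-\dim G$. The moment map $\mu:M\to\g^*$ is $\langle\mu(v),Y\rangle=\frac12\omega(Yv,v)$, and the symplectic reduction is the reduced affine cone
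$$X=X(G,M)=\mu^{-1}(0)\git G .$$
Over $\C$ this is the hyperk\"ahler quotient of $M$ at level zero. It may be reducible. Call $v\in M$ {\em closed} if $\mu(v)=0$ and the orbit $Gv$ is closed, and {\em stable} if in addition its stabilizer is finite. The closure $X^{\st}\subset X$ of the image of the stable vectors is a possibly empty union of components of dimension $2d$.

Kirwan \cite{kirwan} gave a procedure for finding the intersection Betti numbers of GIT quotients of smooth varieties. To our knowledge the same problem for $X$ has been solved only in special families, notably tori \cite{proudfoot-webster}, quivers \cite{bozec-schiffmann,dhsm} and Uhlenbeck spaces \cite{bfg}. Theorem~\ref{main} solves it for all pairs. The starting point is a count of the zeros of $\mu$ over a finite field, for which we need some conventions.

A pair is {\em degenerate} if a non-trivial central torus acts trivially on $M$. A connected reductive subgroup $K\subset G$ gives a new pair $(G[K],M^K)$, where $G[K]=N_G(K)^\circ/K$. We say that $K$ is {\em relevant} if this pair is non-degenerate. Relevant tori will be called {\em flats}. The flats inside a maximal torus are the identity components of the intersections of kernels of roots and of weights of $M$. In characteristic zero there are finitely many conjugacy classes of relevant subgroups. Indeed there are finitely many classes of semisimple subgroups $D$ \cite{richardson}, and if $D=[K,K]$ then the connected centre of $K$ is a flat of $(Z_G(D)^\circ,M^D)$.

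Over $\F_q$ we consider all forms of the reductions of finitely many complex pairs, with arbitrary trivial summands added. The finite list is specified in Section~\ref{general}, and the characteristic $p$ is large in terms of it. A relevant subgroup then means a conjugate of the reduction of a relevant subgroup. We write $|V|$ for the number of $\F_q$-points of $V$. Sums over vectors or subgroups run over those defined over $\F_q$.

An {\em invariant} is a function $f$ on isomorphism classes of pairs over finite fields of characteristic $p$. For a pair over $\F_q$, let $f_n$ be the value of $f$ after extending scalars to $\F_{q^n}$. ``For admissible $n$'' will mean: for all $n\equiv1$ modulo some integer depending on the pair. We call $f$ {\em polynomial} if for each pair there is a polynomial whose value at $q^n$ is $f_n$ for admissible $n$. We then regard $f$ as a polynomial in $q$ and write $f(0)$ for its constant term. {\em Rational}, {\em constant} and {\em bounded} invariants are defined in the same way.

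We will repeatedly use Lang's theorem in the following form. Let $O$ be a homogeneous space of $G$, let $\Gamma$ be the component group of the stabilizer of a rational point, and let $y_w$ be the twist of this point by $w\in\Gamma$. For a $G(\F_q)$-invariant function $\phi$,
\begin{equation}\label{lang}
\sum_{y\in O}\frac{|G_y^\circ|}{|G|}\,\phi(y)=\frac1{\#\Gamma}\sum_{w\in\Gamma}\phi(y_w),
\end{equation}
where on the right $w$ runs over the whole finite group. For admissible $n$ the same points $y_w$ serve over $\F_{q^n}$.

\begin{proposition}\label{count}
The invariant $A$ defined in \eqref{defA} below is polynomial, and
\begin{equation}\label{zeros}
q^{-d}\,\frac{|\mu^{-1}(0)|}{|G|}=\sum_{S\ {\rm flat}}\frac{|Z_G(S)|}{|G|}\;\frac{\eps(S)\,q^{\dim S}}{|S|}\;A(G[S],M^S).
\end{equation}
\end{proposition}

To define the sign $\eps(S)$, group the non-zero weights of the torus $S$ on $M$, with multiplicity, into couples $\pm\chi$. Let $P$ be the product of one member of each couple, in the symmetric algebra of the character lattice. The Galois action of Frobenius sends $P$ to $\eps(S)P$. This sign is multiplicative in $M$ and equals $1$ on cotangent representations $T^*V$. For $S\subset S'$ we have $\eps_M(S')=\eps_M(S)\,\eps_{M^S}(S'/S)$.

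Next fix a non-trivial additive character $\psi$ of $\F_q$, and for $Y\in\g$ form the Gauss sum
$$\gamma_M(Y)=q^{-m}\sum_{v\in M}\psi\langle\mu(v),Y\rangle .$$
Let $k=\dim\ker(Y|M)$. If $k$ is even then $\gamma_M(Y)=\pm q^{k/2}$, with the plus sign exactly when the non-degenerate part of the quadratic form $\omega(Yv,v)$ is split. If $k$ is odd then $\gamma_M(Y)$ changes sign when $Y$ is multiplied by a non-square, so these terms drop out of sums over cones. Let $\mob$ be the M\"obius function of the poset of flats defined over $\F_q$. We set
\begin{equation}\label{defA}
\nu(S)=\eps(S)\sum_{e\in\g^S\ {\rm nilpotent}}\gamma_{M^S}(e),\qquad\quad
A(G,M)=\frac1{|G|}\sum_{S\ {\rm flat}}\mob(1,S)\,\nu(S),
\end{equation}
with the convention that $A=0$ on degenerate pairs.

\begin{proof}
As in \cite[Proposition 1]{hausel}, orthogonality of characters gives
\begin{equation}\label{fourier}
|\mu^{-1}(\xi)|=q^d\sum_{Y\in\g}\gamma_M(Y)\,\psi\langle-\xi,Y\rangle .
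\end{equation}
Write $Y=s+e$ for the Jordan decomposition. There is a smallest flat $S$ whose Lie algebra $\fs$ contains $s$, and we say that $s$ is regular in $\fs$. Then $\g^s=\g^S$ and $M^s=M^S$. On the orthogonal complement of $M^S$, of dimension $2r$ say, the form $\omega(Yv,v)$ is non-degenerate. Its discriminant is $(-1)^r\det s=P(s)^2$ up to squares, and this is a square in $\F_q$ exactly when $\eps(S)=1$. Hence
\begin{equation}\label{jordan}
\gamma_M(s+e)=\eps(S)\,\gamma_{M^S}(e).
\end{equation}
The flats of $(G[S],M^S)$ correspond to the flats $S'\supset S$, so
\begin{equation}\label{AS}
\eps(S)\,|G[S]|\,A(G[S],M^S)=\sum_{S'\supset S}\mob(S,S')\,\nu(S').
\end{equation}
The number of regular elements of $\fs'$ is $\sum_{S\subset S'}\mob(S,S')q^{\dim S}$. Therefore multiplying \eqref{AS} by $q^{\dim S}$ and summing over $S$ gives $\sum_Y\gamma_M(Y)$. With \eqref{fourier} this proves \eqref{zeros}.

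Applying \eqref{lang} to the classes of flats and to the nilpotent orbits shows that $A$ is rational, with coefficients in $\Q$. A rational function whose values at infinitely many integers have bounded denominators is a polynomial. So it remains to bound the denominators of $A_n$, and we may assume that the pair is non-degenerate.

{\em Denominators at $p$.} Let $B_1,\dots,B_k$ be rational Borel subgroups. Let $U$ be the intersection of their unipotent radicals and $\fu$ the intersection of the corresponding Lie algebras. These preserve a rational Lagrangian $L\subset M$. For $Y\in\fu$ and $l\in L$ we have $\langle\mu(v+l),Y\rangle=\langle\mu(v),Y\rangle+\omega(Yv,l)$. Summing over $l$ first,
$$\sum_{Y\in\fu}\gamma_M(Y)=\sum_{\bar v\in M/L}\ \sum_{Y\in\fu_{\bar v}}\psi\langle\mu(v),Y\rangle .$$
The inner sum is $0$ or $|\fu_{\bar v}|$, and the exponential map gives $|\fu_{\bar v}|=|U_{\bar v}|$. Thus the total is $|U|$ times a number of $U(\F_q)$-orbits.

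For nilpotent $e$ let $\beta(e)$ be the number of rational Borel subgroups containing $\exp e$. Expanding $\beta(e)^k$ as a sum over $k$-tuples, and noting that $|\bigcap B_i|/|U|$ is prime to $p$, we find
$$|G|^{-1}\sum_e\gamma_M(e)\,\beta(e)^k\in\Z_{(p)} .$$
Now $\beta(e)\equiv1\bmod p$, because it counts the fixed points of a $p$-element on a set of size $\equiv1\bmod p$. Taking $k=p^j$ and passing to the $p$-adic limit gives $|G|^{-1}\sum_e\gamma_M(e)\in\Z_{(p)}$. The same argument for $(Z_G(S),M^S)$ gives $\nu(S)/|Z_G(S)|\in\Z_{(p)}$. By \eqref{lang} the power of $p$ in the denominator of $A_n$ is bounded.

{\em Denominators prime to $p$.} Here we add a generic coadjoint orbit, a device used for quivers in \cite{hlrv} and for $G$-bundles in \cite{jakob-yun}. We may assume that $q$ is large. For each rational maximal torus $T$ choose, compatibly with conjugation, a regular $\xi_T\in\ft^*(\F_q)$ which is non-zero on the Lie algebra of every non-trivial flat of $T$ over $\bar\F_q$. Let $N$ be the number of positive roots. The Kazhdan--Springer formula (\cite{kazhdan}, \cite[Theorem 7.3.3]{letellier}) states that
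$$\sum_{\eta\in G(\F_q)\xi_T}\psi\langle\eta,s+e\rangle=\frac{\sigma_T\,q^N}{|Z_G(s)|}\sum_{g\in G,\ g^{-1}s\in\ft}\psi\langle\xi_T,g^{-1}s\rangle\;Q^{Z_G(s)}_{gTg^{-1}}(e),$$
where $\sigma_T=\pm1$ and the $Q$ are Green functions. The sum of $\psi\langle-\xi_T,s\rangle$ over the regular $s\in\fs$ is $\mob(1,S)$. So summing \eqref{fourier} over the orbit of $\xi_T$ and using \eqref{jordan} gives
$$\frac{|\mu^{-1}(\xi_T)|}{|T|}=\sigma_T\,q^{d+N}\sum_{S\subset T}\frac{\mob(1,S)\,\eps(S)}{|Z_G(S)|}\sum_{e}\gamma_{M^S}(e)\,Q_T^{Z_G(S)}(e).$$
For a connected reductive group $L$ one has $\sum_{T\subset L}|T|\,Q^L_T(e)=|L|$ \cite[7.14]{deligne-lusztig}. Consequently
$$q^{d+N}A(G,M)=\sum_T\frac{|T|}{|G|}\;\sigma_T\,\frac{|\mu^{-1}(\xi_T)|}{|T|}.$$
The identity component of the stabilizer in $T$ of a vector $v$ is a flat, on whose Lie algebra $\mu(v)$ vanishes. So $T$ acts on $\mu^{-1}(\xi_T)$ with finite stabilizers, whose orders are bounded in terms of the weights of $M$. By \eqref{lang} the right hand side has bounded denominator.
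\end{proof}

\section{Reductions by an arbitrary reductive group}\label{general}

We first localize the count on $X$. For a closed vector $v$ put $H_v=G_v^\circ$ and $N_v=(\g v)^\perp/\g v$. The pair $(H_v,N_v)$ is the {\em slice} at $v$. Let $\Lambda(G,M)$ be the fibre of $\mu^{-1}(0)\to X$ over the vertex. Let $X_\delta$ be the union of the components of $X$ of dimension $2(d+\delta)$. The next lemma collects standard facts.

\begin{lemma}\label{slice}
Let $(G,M)$ be a pair over a field of characteristic zero, and let $v$ be a rational closed vector with image $x\in X$.
\begin{enumerate}
\item[(a)] $M\cong N_v\oplus T^*(\g/\h_v)$ as symplectic $G_v$-modules. In particular the slice has the same value of $d$.
\item[(b)] The fibre of $\mu^{-1}(0)\to X$ over $x$ is $G\times^{G_v}\Lambda(H_v,N_v)$.
\item[(c)] The \'etale germ of $X^{\st}$ at $x$ is that of $X^{\st}(H_v,N_v)/\pi_0(G_v)$ at the vertex. The same holds for each $X_\delta$.
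\item[(d)] Let $K\subset G$ be connected reductive. A vector $u\in M^K$ is closed for $(G,M)$ if and only if it is closed for $(G[K],M^K)$. Its slice in the second pair is then $(H_u[K],N_u^K)$.
\item[(e)] $\dim\Lambda(G,M)\le m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subspace $\g v$ is isotropic and $G_v$ is reductive. So $M=N_v\perp(\g v\oplus E)$ with $E$ a $G_v$-stable isotropic subspace dual to $\g v$, which is (a).

Luna's theorem \cite{luna} reduces (b) and (c) to the $G_v$-scheme $Z=\mu^{-1}(0)\cap(v+N_v+E)$. The components of $\mu$ along an invariant complement of $\h_v$ cut out of $v+N_v+E$ a smooth symplectic germ with tangent space $N_v$. The remaining components are its moment map. By the equivariant formal Darboux theorem (see \cite[\S5]{knop}), the completion of $Z$ at $v$ is equivariantly isomorphic to the completion at $0$ of the zero fibre in $N_v$. Passing to $G_v$-finite functions, the two schemes become isomorphic over the completed local rings of their quotients. This identifies the central fibres and the stable loci. We obtain (b), and Artin approximation \cite[Corollary 2.6]{artin} gives (c).

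In (d) the functional $\mu(u)$ is $K$-invariant and kills $\fk$, so it vanishes if and only if it vanishes on $\g^K$. The orbit $Gu$ is closed if and only if $N_G(K)u$ is closed \cite{luna2}. The slice is as stated because taking $K$-invariants is exact.

By the Hilbert--Mumford criterion, $\Lambda$ is covered by finitely many sets $GV$, where $V$ is a smooth subvariety of $\mu^{-1}(0)$ lying in an isotropic subspace. For $u\in V$ and $w\in T_uV$ we have $\omega(Yu,w)=\langle d\mu(w),Y\rangle=0$, and $\g u$ is isotropic. So $GV$ is isotropic, which gives (e).
\end{proof}

On a dense open subset of $X$ the dimension of $H_v$ is locally constant. There $X$ is locally a finite quotient of the symplectic space $N_v^{H_v}$. Hence $X$ is the union of the $X_\delta$ with $\delta\in\Z$.

For a relevant subgroup $K$, denote by a prime the sum of the non-trivial $K$-isotypic components of a module. Define a symplectic $K$-module $M_K$ by
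\begin{equation}\label{transverse}
M'\cong M_K\oplus T^*(\g/\fk)',
\end{equation}
if there is one. It is unique, by Witt cancellation on the multiplicity spaces. By Lemma~\ref{slice}(a) and the same cancellation, neither its existence nor its isomorphism class changes when $(G,M)$ is replaced by a slice with $K\subset H_v$.

Starting from a complex pair and repeatedly forming slices and the pairs $(G[K],M^K)$ and $(K,M_K)$, we meet only finitely many pairs. This is our list. For large $p$, Lemma~\ref{slice} (with $K$ relevant) holds for all their forms over all $\F_q$. Otherwise an ultraproduct of counterexamples with $p\to\infty$ would give a pair and a vector over a field of characteristic zero. The isomorphisms and \'etale neighbourhoods provided there by the lemma spread out over a finitely generated ring, and so specialize to almost all factors.

Now define two operations on invariants:
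\begin{eqnarray*}
\Big(\int f\Big)(G,M)&=&\sum_{v\ {\rm closed}}\frac{|H_v|}{|G|}\,f(H_v,N_v),\\
(c*f)(G,M)&=&\sum_{K\ {\rm relevant}}\frac{|N_G(K)^\circ|}{|G|}\;c(K)\,f(G[K],M^K).
\end{eqnarray*}
We use two kinds of coefficients $c(K)$. The first is $c(K,M_K)$ for an invariant $c$, taken to be zero if $M_K$ does not exist. The second is $\kappa(K)$, equal to $\eps(K)q^{\dim K}/|K|$ if $K$ is a torus and to zero otherwise. Both kinds are unchanged on passing to a slice. If $f$ vanishes on degenerate pairs then so does $\int f$, and
\begin{equation}\label{commute}
\int(c*f)=c*\int f .
\end{equation}
Indeed, by Lemma~\ref{slice}(d) both sides equal
$$\sum_{v\ {\rm closed}}\ \sum_{K\subset H_v}\frac{|K|\,|H_v[K]|}{|G|}\;c(K)\,f(H_v[K],N_v^K).$$
Here we use that the slices of a degenerate pair are degenerate, so that a subgroup relevant for a slice is relevant for $(G,M)$.

Call $f$ {\em homogeneous} if adding a trivial symplectic plane to $M$ divides $f$ by $q$.

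\begin{lemma}\label{local}
There is a bounded homogeneous invariant $a$ with $\int a=A$.
\end{lemma}

\begin{proof}
The invariant $\lambda=q^{-d}|\Lambda(G,M)|/|G|$ is homogeneous, and it is bounded by Lemma~\ref{slice}(e). Every rational point of $X$ is the image of a rational closed vector, by Lang's theorem. So by Lemma~\ref{slice}(b), $\int\lambda$ is the left hand side of \eqref{zeros}. In other words $\int\lambda=\kappa*A$.

Put $a=0$ on degenerate pairs. On the other pairs define $a$ by induction on $\dim G$ from the equation $\lambda=\kappa*a$. This equation then holds on degenerate pairs as well. For if $S_0$ is the largest central torus acting trivially, both sides are $\kappa(S_0)$ times their values on $(G/S_0,M)$. By induction and \eqref{lang}, $a$ is bounded and homogeneous. By \eqref{commute} we have $\kappa*\int a=\kappa*A$. Since $\int a$ and $A$ both vanish on degenerate pairs, induction gives $\int a=A$.
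\end{proof}

We turn to intersection cohomology, identifying $\bar\Q_\ell$ with $\C$. For a cone $C$ of pure dimension $2r$ over $\F_q$ consider the traces of Frobenius
$$q^{-r}\sum_k(-1)^k\tr(F\,|\,IH^k(C))\qquad{\rm and}\qquad q^{-r}\sum_k(-1)^k\tr(F\,|\,IH_c^k(C)).$$
We denote them by $i$ and $I$ when $C=X^{\st}$, and by $j_\delta$ and $J_\delta$ when $C=X_\delta$. The group $IH^k(C)$ is the stalk of the intersection complex at the vertex. Hence it is pure of weight $k$, and for $r>0$ it vanishes when $k\ge2r$ \cite{bbd}. So $i$ and $j_\delta$ are bounded, and they are clearly homogeneous.

Say that an invariant $f$ {\em has non-negative weights} if, for each pair and admissible $n$,
$$f_n=f(0)+\sum_l z_l\alpha_l^n$$
with a constant $f(0)$ and finitely many $z_l,\alpha_l\in\C$ satisfying $|\alpha_l|>1$. By Poincar\'e duality $I$ and $J_\delta$ have non-negative weights. Their constant term is $1$ if the cone is a point and $0$ otherwise. In particular $I(0)=0$ for every pair except $(1,0)$.

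By Lemma~\ref{slice}(c), the stalk of the intersection complex at $x$ is the $\pi_0(G_v)$-invariant part of the stalk at the vertex of the slice. The trace of Frobenius on it is therefore the average of the traces for the twists of $v$. So \eqref{lang} and the Grothendieck trace formula give
\begin{equation}\label{trace}
\int i=I,\qquad\int j_\delta=J_\delta .
\end{equation}

The following separation of weights is modelled on the arguments of Kazhdan--Lusztig \cite{kazhdan-lusztig} and Proudfoot--Webster \cite{proudfoot-webster}. The point is that no duality is needed for $f$.

\begin{proposition}\label{expand}
Let $f$ be a bounded homogeneous invariant such that $\int f$ has non-negative weights. Then there is a constant invariant $c$, defined on pairs with $M^G=0$, such that $f=c*i$ and $\int f=c*I$.
\end{proposition}

\begin{proof}
When $M^G=0$, the term $K=G$ of $(c*i)(G,M)$ is $c(G,M)$. So the equation $f=c*i$ on such pairs defines an invariant $c$ by induction on $\dim G$. By homogeneity the equation holds on all pairs. As $i$ vanishes on degenerate pairs, \eqref{commute} and \eqref{trace} give $\int f=c*I$.

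Suppose that $c$ is constant for groups of smaller dimension than $G$, and let $M^G=0$. By \eqref{lang}, the terms $K\ne G$ in the two equations are, for admissible $n$, fixed linear combinations of sequences $i_n$ and $I_n$ respectively. The first equation then shows that $c_n(G,M)$ is bounded. The second shows that it has non-negative weights. A combination of exponentials of modulus greater than one which is bounded on an arithmetic progression vanishes on it. Hence $c_n(G,M)$ is constant for admissible $n$.
\end{proof}

Proposition~\ref{expand} applies to $a$, by Proposition~\ref{count} and Lemma~\ref{local}. It also applies to $j_\delta$. We obtain constant invariants $c$ and $b_\delta$ with
\begin{equation}\label{both}
A=c*I,\qquad J_\delta=b_\delta*I .
\end{equation}
Here $c(1,0)=1$, so the term $K=1$ of $c*I$ is $I(G,M)$. (For a degenerate pair this term is absent, and $I=0$.) By induction $I$ is polynomial, and then so is $J_\delta$.

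To read off Betti numbers, enlarge $\F_q$ until $q$ and the Frobenius eigenvalues on $IH^*_c(X)$ generate a torsion-free group. Distinct elements of this group give independent exponentials on every arithmetic progression. By purity, eigenvalues from different degrees cannot cancel. Polynomiality therefore forces each eigenvalue on $IH^k_c$ to be an integral power of $q$. So $k$ is even and the eigenvalue is $q^{k/2}$. For large $p$ the Betti numbers agree with those over $\C$ \cite[\S6]{bbd}.

Finally, a non-zero closed vector $v$ is a stable vector of $(G[K],M^K)$ for $K=H_v$. Conversely, stable vectors of these pairs are closed in $M$. Thus the polynomials $I$ decide whether $X$ is a point. Writing $IP_t=\sum_k\dim IH^k\,t^k$, we have proved:

\begin{theorem}\label{main}
Let $M$ be any symplectic representation of a connected complex reductive group $G$. Reduce the pair to $\F_q$, where $q=p^r$ with $p$ large and $r$ sufficiently divisible. Then
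$$IP_t(X^{\st})=t^{2d}\,I\big|_{q=t^{-2}},\qquad IP_t(X)=\sum_\delta t^{2(d+\delta)}J_\delta\big|_{q=t^{-2}}.$$
The polynomials $I,J_\delta$ and the numbers $c,b_\delta$ are determined for all pairs over $\F_q$ by the following induction on $\dim G$. We have $I(1,0)=c(1,0)=1$, and adding a trivial plane to $M$ multiplies $I$ and $J_\delta$ by $q$. Suppose that $M^G=0$.
\begin{enumerate}
\item[(i)] If $G\neq1$, then $I(G,M)$ has constant term zero and
$$I(G,M)+c(G,M)=A(G,M)-\sum_{K\ne1,G}\frac{|N_G(K)^\circ|}{|G|}\;c(K,M_K)\,I(G[K],M^K),$$
where $A$ is the explicit polynomial \eqref{defA}.
\item[(ii)] The constant term of $J_\delta(G,M)$ is $1$ if $X$ is a point and $\delta=-d$, and is zero otherwise. Moreover
$$J_\delta(G,M)-b_\delta(G,M)=\sum_{K\ne G}\frac{|N_G(K)^\circ|}{|G|}\;b_\delta(K,M_K)\,I(G[K],M^K).$$
The cone $X$ is a point if and only if, over a sufficiently divisible extension, the polynomials $I(G[K],M^K)$ are constant for all relevant $K$.
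\end{enumerate}
The sums run over the relevant subgroups $K$ for which $M_K$ exists.
\end{theorem}

By \eqref{lang} the recursion uses only finite Lie-theoretic data: classes of reductive subgroups with their branching rules, nilpotent orbits with the ranks and discriminants of their quadratic forms, and component groups. The orbits of $G$ on $M$ are not needed. Disconnected groups are covered too. In that case $X(G,M)=X(G^\circ,M)/\pi_0(G)$, and one averages $J_\delta$ over the twists of $(G^\circ,M)$ by $\pi_0(G)$.

For a torus the coefficient $c$ is easily found. Let $(S,N)$ be a non-degenerate pair with $S$ a torus and $N^S=0$. Taking constant terms in \eqref{both} gives $c(S,N)=A(S,N)(0)$. Only the flat $S$ itself contributes to the constant term of \eqref{defA}. The polynomial $|S|$ has constant term $(-1)^{\rho(S)}$, where $\rho(S)$ is the split rank. Hence
\begin{equation}\label{torus}
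c(S,N)=(-1)^{\rho(S)}\,\eps(S)\,\mob(1,S).
\end{equation}

\section{Reductions by $\SL_2$}

Let $G=\SL_2$, and let $M\ne0$ be a sum of $k$ non-trivial irreducible representations. Let $2z$ be the dimension of its zero weight space. The relevant subgroups are $1$, the maximal tori and $G$. The sign $\eps$ is $1$ on split tori and $(-1)^{m-z}$ on non-split tori.

The $q^2-1$ non-zero nilpotent elements have kernels of dimension $k$. If $k$ is odd they contribute nothing. If $k$ is even, each contributes $q^{k/2}$ once we pass to a quadratic extension. With $\eta=0$ and $\eta=1$ in the two cases, \eqref{defA} reads
$$A=\frac{q^m+\eta\,(q^2-1)\,q^{k/2}}{q(q^2-1)}-\frac{q^z}2\left(\frac1{q-1}+\frac{(-1)^{m-z}}{q+1}\right).$$

Assume that $m-z\ge4$. If $z=0$ then $M_T$ does not exist for a maximal torus $T$. If $z>0$ then $M_T$ exists and has dimension $2(m-z-2)\ge4$. In that case, by \eqref{torus}, the tori contribute $\frac12(1-(-1)^{m-z})q^z$ to the sum in Theorem~\ref{main}(i). Subtracting this and discarding the constant term leaves the monomials $q^{m-3},q^{m-5},\dots$ of exponent greater than $z$, together with $\eta\,q^{k/2-1}$ if $k>2$. No slice with $H_v\ne1$ has a point as the reduction of its non-trivial part, so $X=X^{\st}$. We arrive at

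\begin{theorem}\label{sl2}
If $m-z\ge4$, the reduction of $M$ by $\SL_2$ has dimension $2m-6$ and
$$IP_t(X)=\sum_{0\le2j<m-z-3}t^{4j}\ +\ \begin{cases}t^{2m-k-4}&\mbox{if $k$ is even and $k\ge4$,}\\0&\mbox{otherwise.}\end{cases}$$
\end{theorem}

For $M=\C^2\otimes\C^k$ the reduction is the closure of the minimal nilpotent orbit of $\mathfrak{so}_k$ when $k\geq5$. For $k=4$ the formula gives $2$, the number of its components. For $M=\mathfrak{sl}_2^{\oplus2g}$ with $g\ge2$ we get $1+t^4+\dots+t^{4g-4}$, in agreement with Mauri \cite{mauri}.

\section{Toric cones and local models of character varieties}

Call a pair {\em ample} if $M$ contains $[\g,\g]^{\oplus4}$ as a $G$-module. If $(G,M)$ is ample, so is $(G[S],M^S)$ for every flat $S$. By \eqref{transverse} so is $(K,M_K)$ for every relevant $K$. We show that for ample pairs only tori contribute to the recursion.

Let $(K,N)$ be ample, with $K$ non-abelian and $N^K=0$. By \eqref{lang}, $A(K,N)$ is a combination with constant coefficients of terms
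$$q^{\frac12\dim\ker(e|N^S)}\big/\,|Z_K(S,e)^\circ|,$$
where $S$ is a flat and $e\in\fk^S$ is nilpotent. Let $r\ge1$ be the dimension of the centralizer of $S$ and $e$ in $[\fk,\fk]$. At $q=0$ the numerator vanishes to order at least $2r$. The order of vanishing of the denominator is the dimension of a maximal unipotent subgroup, which is at most $r$. So $A(K,N)(0)=0$. In the constant term of $A=c*I$ only subgroups with no fixed vector in $N$ appear, and these are not tori. Induction on $\dim K$ now gives $c(K,N)=0$.

Next let $(G,M)$ be ample and non-degenerate, and let $S$ be a flat. The module $M_S$ exists, because over $\F_q$ a symplectic representation of a torus is determined by its weights. Every non-zero weight of $S$ on $M\oplus\g$ occurs in $M_S$. So the flats of $(S,M_S)$ are the flats of $(G,M)$ contained in $S$, and \eqref{torus} holds with the M\"obius function of $(G,M)$.

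Put $\tau(S)=(-1)^{\rho(S)}|S|$, which is multiplicative in exact sequences. The identity $A=c*I$ for the pair $(G[S],M^S)$ becomes
$$\tau(S)\,\eps(S)\,|G[S]|\,A(G[S],M^S)=\sum_{S'\supset S}\mob(S,S')\;\tau(S')\,\eps(S')\,|G[S']|\,I(G[S'],M^{S'}).$$
When we sum over $S$, the right hand side collapses to $|G|\,I(G,M)$. The left hand side is given by \eqref{AS}.

If $G$ is semisimple, then moreover $X=X^{\st}$. To see this, it suffices to find a non-zero closed vector in the non-trivial part of each slice with $H_v\ne1$. If $H_v$ is non-abelian, take a vector of weight zero. If it is a torus, some weight $\chi\neq0$ has multiplicity at least two. Then take the sum of two $\omega$-orthogonal non-zero vectors of weights $\pm\chi$. This establishes

\begin{theorem}\label{closed}
Suppose that $(G,M)$ is non-degenerate and that $M$ contains $[\g,\g]^{\oplus4}$. Then $IP_t(X^{\st})=t^{2d}I|_{q=t^{-2}}$, where, for $q$ as in Theorem~\ref{main},
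\begin{equation}\label{closedform}
I=\frac1{|G|}\sum_{S\subset S'}(-1)^{\rho(S)}\,|S|\;\mob(S,S')\,\eps(S')\sum_{e\in\g^{S'}\ {\rm nilpotent}}\gamma_{M^{S'}}(e).
\end{equation}
The outer sum runs over nested flats. If $G$ is semisimple then $X^{\st}=X$.
\end{theorem}

Let $G$ be a split torus of rank $r$ and $M=T^*V$. Expanding $q^{\dim V^{S'}}$ in powers of $q-1$ turns \eqref{closedform} into
$$\sum_B(-1)^{r-{\rm rk}\,B}(q-1)^{\#B-{\rm rk}\,B},$$
summed over the sub-multisets $B$ of the weights of $V$. This is the Tutte polynomial evaluated at $(0,q)$, which is the formula of Proudfoot and Webster \cite{proudfoot-webster}.

Now consider the character variety of a closed surface $\Sigma$ of genus $g\ge2$, for a semisimple group $G$. By \cite{goldman-millson}, its germ at a reductive representation $\varrho$ with centralizer $H$ is that of $X(H,H^1(\Sigma,{\rm ad}\,\varrho))$. The module $H^1(\Sigma,{\rm ad}\,\varrho)$ contains $\h^{\oplus2g}$. So \eqref{closedform}, averaged over $\pi_0(H)$, gives the local intersection cohomology at every point.

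At the trivial representation $M=\g^{\oplus2g}$. All the signs $\eps$ are $1$, and $\gamma_{M^S}(e)=q^{g\dim\ker(e|\g^S)}$. For $\Sp_4$ and $G_2$ put $u=q^2$. Collecting the terms with $\dim S'=0,1,2$ gives
$$I=\theta_0-\left(\frac{2u^{2g}}{(u-1)^2}+\frac{2u^g}{u-1}\right)+\theta_2,$$
where for $\Sp_4$
$$\theta_0=\frac{u^{5g-2}}{(u-1)(u^2-1)}+\frac{u^{3g-2}+u^{2g-1}}{u-1}+u^{g-1},\qquad\theta_2=\frac{u^{g+1}(u+2)}{(u-1)(u^2-1)},$$
and for $G_2$
$$\theta_0=\frac{u^{7g-3}}{(u-1)(u^3-1)}+\frac{u^{4g-3}+u^{3g-2}}{u-1}+u^{2g-2}+u^{g-1},\qquad\theta_2=\frac{u^{g+1}(u^2+2u+2)}{(u-1)(u^3-1)}.$$

\begin{corollary}
In genus two, the local intersection Poincar\'e polynomial of the character variety at the trivial representation is
\begin{eqnarray*}
1+t^4+3t^8+2t^{12}+t^{16}&&\mbox{for }\Sp_4,\\
1+t^4+t^8+3t^{12}+4t^{16}+3t^{20}+t^{24}&&\mbox{for }G_2.
\end{eqnarray*}
\end{corollary}

\begin{remark}
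When $M$ is the space of representations of a doubled quiver and $G$ is the base change group modulo scalars, \eqref{defA} is Hua's formula \cite{hua} for the Kac polynomial. The identity $A=c*I$ then plays the role of the description of Kac polynomials by a generalized Kac--Moody algebra generated by intersection cohomology, due to Bozec--Schiffmann \cite{bozec-schiffmann} and Davison--Hennecart--Schlegel Mejia \cite{dhsm}. Outside type $A$ there is no such algebra, and the sum over reductive subgroups takes its place.

For general pairs, \eqref{zeros} is a numerical counterpart of the BPS decomposition of the Borel--Moore homology of the stack $\mu^{-1}(0)/G$, proved in \cite{bdikp,hennecart-kinjo}. We have not used that theorem. It expresses the homology of the stack through BPS sheaves, which in general have further constituents besides the intersection complex of $X$.

Theorem~\ref{main} also shows that $IH^*(X)$ vanishes in odd degrees. It decides for every pair whether $\mu^{-1}(0)$ contains a stable vector, the condition being $I\neq0$. For quivers this was settled by Crawley-Boevey \cite{crawley-boevey}.
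\end{remark}

\begin{thebibliography}{99}
\bibitem{artin} M. Artin, Algebraic approximation of structures over complete local rings, {\em Publ. Math. IH\'ES} 36 (1969).
\bibitem{bbd} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, {\em Ast\'erisque} 100 (1982).
\bibitem{bozec-schiffmann} T. Bozec and O. Schiffmann, Counting absolutely cuspidals for quivers, {\em Math. Z.} 292 (2019).
\bibitem{bfg} A. Braverman, M. Finkelberg and D. Gaitsgory, Uhlenbeck spaces via affine Lie algebras, in {\em The unity of mathematics}, Progr. Math. 244, Birkh\"auser, 2006.
\bibitem{bdikp} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo and T. P\u{a}durariu, Cohomology of symmetric stacks, arXiv:2502.04253.
\bibitem{crawley-boevey} W. Crawley-Boevey, Geometry of the moment map for representations of quivers, {\em Compositio Math.} 126 (2001).
\bibitem{dhsm} B. Davison, L. Hennecart and S. Schlegel Mejia, BPS algebras and generalised Kac--Moody algebras from 2-Calabi--Yau categories, arXiv:2303.12592.
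\bibitem{deligne-lusztig} P. Deligne and G. Lusztig, Representations of reductive groups over finite fields, {\em Ann. of Math.} 103 (1976).
\bibitem{goldman-millson} W. Goldman and J. Millson, The deformation theory of representations of fundamental groups of compact K\"ahler manifolds, {\em Publ. Math. IH\'ES} 67 (1988).
\bibitem{hausel} T. Hausel, Betti numbers of holomorphic symplectic quotients via arithmetic Fourier transform, {\em Proc. Natl. Acad. Sci. USA} 103 (2006).
\bibitem{hlrv} T. Hausel, E. Letellier and F. Rodriguez-Villegas, Positivity for Kac polynomials and DT-invariants of quivers, {\em Ann. of Math.} 177 (2013).
\bibitem{hennecart-kinjo} L. Hennecart and T. Kinjo, The BPS decomposition theorem, preprint, 2025.
\bibitem{hua} J. Hua, Counting representations of quivers over finite fields, {\em J. Algebra} 226 (2000).
\bibitem{jakob-yun} K. Jakob and Z. Yun, Counting absolutely indecomposable $G$-bundles, arXiv:2412.19116.
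\bibitem{kazhdan} D. Kazhdan, Proof of Springer's hypothesis, {\em Israel J. Math.} 28 (1977).
\bibitem{kazhdan-lusztig} D. Kazhdan and G. Lusztig, Schubert varieties and Poincar\'e duality, {\em Proc. Sympos. Pure Math.} 36 (1980).
\bibitem{kirwan} F. Kirwan, Rational intersection cohomology of quotient varieties, {\em Invent. Math.} 86 (1986).
\bibitem{knop} F. Knop, Classification of multiplicity free symplectic representations, {\em J. Algebra} 301 (2006).
\bibitem{letellier} E. Letellier, {\em Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. 1859, Springer, 2005.
\bibitem{luna} D. Luna, Slices \'etales, {\em M\'em. Soc. Math. France} 33 (1973).
\bibitem{luna2} D. Luna, Adh\'erences d'orbite et invariants, {\em Invent. Math.} 29 (1975).
\bibitem{mauri} M. Mauri, Intersection cohomology of rank 2 character varieties of surface groups, {\em J. Inst. Math. Jussieu} 22 (2023).
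\bibitem{proudfoot-webster} N. Proudfoot and B. Webster, Intersection cohomology of hypertoric varieties, {\em J. Algebraic Geom.} 16 (2007).
\bibitem{richardson} R. W. Richardson, A rigidity theorem for subalgebras of Lie and associative algebras, {\em Illinois J. Math.} 11 (1967).
\end{thebibliography}

\end{document}
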